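# Weak solutions past contact for a three-dimensional incompressible fluid interacting with a Koiter shell

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eberlein and Růžička constructed weak solutions for a Navier–Stokes fluid flowing through a linearly elastic Koiter shell, as long as the shell stays in a tubular neighbourhood of its rest position. We construct solutions that persist when the shell leaves this neighbourhood, and when it squeezes out the fluid and touches itself or a rigid wall on an arbitrary set. In particular, solutions exist for all time and all finite-energy data in a circular tube, and for an undamped plate above a rigid bottom in three dimensions.

## 1. Introduction

Eberlein and Růžička [ER] couple the three-dimensional incompressible Navier–Stokes equations to a linear Koiter shell with transverse displacement $\eta$, under natural in- and outflow conditions. Their solution exists until $\|\eta\|_\infty$ reaches the width $\kappa$ of a tubular neighbourhood of the reference surface. Global existence therefore requires small data. Their theorem builds on [CDEG, G, LR].

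The later three-dimensional results for incompressible fluids known to me also stop at the first contact. These include the results of Muha and Schwarzacher [MS] for nonlinear Koiter shells and of Mîndrilă and Roy [MR] for Navier slip. For a periodic plate, Bukal, Kukavica, Li and Muha exclude contact under extra regularity [BKLM1], or under a bound on the initial energy in terms of the mean height [BKLM2].

Global results for large data are known in two other settings.

* In two dimensions, Casanova, Grandmont and Hillairet [CGH] constructed global weak solutions for a beam above a flat bottom, allowing contact. They use stream functions and the Lipschitz regularity of the beam. Neither is available in three dimensions. For two-dimensional strong solutions, contact is excluded in [GH, Liu].
* For compressible fluids, solutions allowing contact are constructed in [KMT, T].

**What is new.** Theorem 1 shows that contact between wetted surfaces does not obstruct existence, in three dimensions and in curved geometry. Corollary 2 gives global existence without smallness for a class of domains that includes the model case of [ER], the straight tube. It also gives the three-dimensional version of [CGH]. No structural damping is assumed, and no defect measure appears.

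The main difficulty is compactness of the velocity, because the usual solenoidal extension and correction operators degenerate at contact. We argue by duality instead. A possible oscillation is the gradient of a harmonic function satisfying a Robin condition on the shell. It must vanish, because the fluid within distance $\varepsilon$ of the contact set has volume $O(\varepsilon^2)$, even when that set has positive area. This estimate uses only the $H^2$ bound given by the energy.

The solenoidal extension along normals is taken from [LR]. Korn's inequality with a loss of integrability appears in [L, ER]; we prove the local version we need. Penalisation of the coupling and of contact is also used in [KMT].

## 2. Setting and results

### 2.1 The system

Let $X$ be $\mathbb R^3$ or $\mathbb T^2\times\mathbb R$, with distance $|x-y|$. Let $\Omega\subset X$ be a bounded Lipschitz domain with $\partial\Omega=M\cup\Gamma$. Here $M$ is a compact $C^4$ surface with boundary, possibly disconnected. The in- and outflow part $\Gamma$ is compact, possibly empty, and $M\cap\Gamma=\partial M$. Write $M^\circ=M\setminus\partial M$, and let $\nu$ and $\nu_\Gamma$ be the outer normals on $M$ and $\Gamma$. Put
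$$\Lambda(q,s)=q+s\nu(q),\qquad J(q,s)=\det(I+s\,d\nu(q)).$$
We assume:

**(G)** For some $\kappa>0$, the map $\Lambda$ is an embedding of $M\times(-\kappa,\kappa)$, the set $\Lambda(M^\circ\times(-\kappa,\kappa))$ misses $\Gamma$, and $\Omega$ coincides near $M$ with $\Lambda(M^\circ\times(-\kappa,0))$.

The admissible domains of [ER] satisfy (G).

An open set $\omega\subset M^\circ$ is elastic, and $M\setminus\omega$ is a rigid wall. In [ER], $\omega=M^\circ$. Let $V=H^2_0(\omega)$, with functions extended by zero to $M$. Let $K$ be a bounded, symmetric, nonnegative bilinear form on $V$, write $K(\eta)=K(\eta,\eta)$, and assume
$$K(\eta)+\|\eta\|_{L^2}^2\ge c\|\eta\|_V^2.$$
The Koiter form of [ER] and the plate energy are examples.

Set $\Phi_\eta(q)=\Lambda(q,\eta(q))$ and $J_\eta(q)=J(q,\eta(q))$. Set $N_\eta=d\Phi_\eta e_1\times d\Phi_\eta e_2$, where $e_1,e_2$ is an oriented orthonormal tangent frame. Then $N_\eta$ is affine in $\nabla\eta$, and $N_\eta\cdot\nu=J_\eta$.

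We normalise the physical constants as in [ER]. With $Du$ the symmetric gradient and $\sigma=2Du-\pi I$, the system is
$$
\begin{aligned}
\partial_tu+(u\cdot\nabla)u&=\operatorname{div}\sigma+f,\quad \operatorname{div}u=0&&\text{in }\Omega_{\eta(t)},\\
u\circ\Phi_\eta&=\partial_t\eta\,\nu&&\text{on }M,\\
\sigma\nu_\Gamma&=\tfrac12(u\cdot\nu_\Gamma)u&&\text{on }\Gamma,\\
2\partial_t^2\eta+\operatorname{grad}K(\eta)&=g-\nu\cdot(\sigma\circ\Phi_\eta)N_\eta&&\text{on }\omega.
\end{aligned}
$$

### 2.2 Configurations with contact

For $\eta\in H^2_0(M^\circ)$, define the winding number $\chi_\eta$ by
$$\int_X\chi_\eta\psi=\int_\Omega\psi+\int_M\int_0^{\eta(q)}(\psi\circ\Lambda)\,J\,ds\,dA,\qquad\psi\in C(X).\tag{1}$$
By the area formula, $\chi_\eta$ is an integer-valued $L^1$ function. Stokes' theorem for the map $(q,\tau)\mapsto\Lambda(q,\tau\eta(q))$ on $M\times[0,1]$, applied first to regular $\eta$, gives
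$$\int_X\chi_\eta\operatorname{div}F=\int_M(F\circ\Phi_\eta)\cdot N_\eta+\int_\Gamma F\cdot\nu_\Gamma,\qquad F\in C^1(X)^3.\tag{2}$$
Thus $\chi_\eta$ is locally constant off the null set $\Phi_\eta(M)\cup\Gamma$.

Call $\eta\in V$ **admissible** if $I+\eta\,d\nu\ge0$ and $0\le\chi_\eta\le1$. This allows touching but forbids interpenetration. By (1), admissibility is preserved under uniform limits of $V$-bounded sequences. The fluid domain is the open set
$$\Omega_\eta=\{x\notin\Phi_\eta(M)\cup\Gamma:\chi_\eta(x)=1\}.$$
It may have cusps and infinitely many components.

Consider the closed set
$$\mathcal E=\{J=0\}\cup\{(q,s):|s|\ge\kappa,\ \Lambda(q,s)\in\Gamma\}.$$
The **contact set** $S(\eta)$ consists of the points having at least two preimages under $\Phi_\eta$, and of the points $\Phi_\eta(q)$ with $(q,\eta(q))\in\mathcal E$. The latter are focal points, and points where the interior of the shell touches $\Gamma$. A point $q\in M$ is **free** if $\Phi_\eta(q)\notin S(\eta)$.

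Suppose $x\in\Phi_\eta(M)\setminus\Gamma$ and $J_\eta>0$ on $\Phi_\eta^{-1}(x)$. Then $x$ has finitely many preimages $q_1,\dots,q_k$, and $\Lambda$ is a diffeomorphism near each $(q_i,\eta(q_i))$. Let $A_i$ be the local image of $\{s>\eta(q)\}$, that is, the outer side of the $i$-th sheet. Raising $\eta$ slightly near the $q_i$ gives a function $\eta^+$ with $x\notin\Phi_{\eta^+}(M)$. By (1),
$$\chi_\eta=c-\sum_{i=1}^k1_{A_i}\quad\text{near }x,\qquad c=\chi_{\eta^+}(x).\tag{3}$$
Admissibility forces $c\ge1$, and it forces $c=1$ when $k=1$.

If $k\ge2$ and $c=1$, we call $x$ a **wet contact point**. The outer sides are then disjoint, and the fluid occupies the gap between them. Let
$$Z(\eta)=S(\eta)\setminus\{\text{wet contact points}\}.$$
So $Z(\eta)$ comprises focal points, contact with $\Gamma$, and contact between outer faces.

Both $S(\eta)$ and $Z(\eta)$ are compact and upper semicontinuous under uniform convergence of admissible $\eta$. For $S$, this follows from the local injectivity of $\Lambda$ where $J\neq0$. For $Z$, note that by (1) the formula $\chi_\eta=1-\sum1_{A_i}$ persists near a wet point under small perturbations of $\eta$. All nearby contact points therefore have $c\le1$ and are wet.

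A compact set is **polar** if it has zero $H^1$-capacity. Equivalently, there are Lipschitz functions $\zeta_j:X\to[0,1]$ that vanish near the set, equal $1$ outside its $1/j$-neighbourhood, and satisfy $\|\nabla\zeta_j\|_2\to0$. Compact $C^1$ curves are polar, as are finite unions of polar sets.

### 2.3 Weak solutions

Write $\mathcal S=\{(t,x):x\in S(\eta(t))\}$. Derivatives of $u$ are taken in $\Omega_{\eta(t)}$, and $u$, $Du$, $\nabla u$ are extended by zero. A **motion** is a pair $(\eta,u)$ with the following properties on every bounded time interval.

* $\eta\in L^\infty_tV\cap W^{1,\infty}_tL^2$, and $\eta(t)$ is admissible for all $t$.
* $u\in L^\infty_tL^2_x$, $Du\in L^2_tL^2_x$ and $\operatorname{div}u=0$.
* Locally off the closed set $\mathcal S$, we have $u\in L^2_tL^m_x$ and $\nabla u\in L^2_tL^r_x$ for all $m<6$ and $r<2$.
* For a.e. $t$ and all symmetric matrix fields $\Psi\in C^1_c(X\setminus\Gamma)$,
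$$\int_{\Omega_\eta}(Du:\Psi+u\cdot\operatorname{div}\Psi)=\int_M\partial_t\eta\;\nu\cdot(\Psi\circ\Phi_\eta)N_\eta.\tag{4}$$

Identity (4) is the no-slip condition, imposed across the contact set as well. Proposition 6 spells out its meaning.

A **test pair** on $[0,T)$ consists of a function $b\in C^3_c([0,T)\times\omega)$ supported on free points, and a field
$$\varphi\in H^1_tL^2(X)\cap L^3_tW^{1,3}(X)\cap L^\infty_tL^4(X)$$
with compact support in $([0,T)\times X)\setminus\mathcal S$. We require $\operatorname{div}\varphi=0$ in $\Omega_{\eta(t)}$ and, with $\beta=J_\eta b$,
$$J\,(\varphi\circ\Lambda)=\beta\,\nu\quad\text{a.e. in some band }\{|s-\eta|<\epsilon\}.\tag{5}$$
Define
$$
\begin{aligned}
\mathcal R(\eta,u;b,\varphi)={}&\int_{\Omega_\eta}\Big(u\cdot\partial_t\varphi-2Du:D\varphi-\tfrac12(u\cdot\nabla)u\cdot\varphi+\tfrac12(u\cdot\nabla)\varphi\cdot u+f\cdot\varphi\Big)\\
&+\int_M\Big(2\partial_t\eta\,\partial_tb+\tfrac12J_\eta\,\partial_t\eta\,b\,\nu\cdot(u\circ\Phi_\eta)+gb\Big)-2K(\eta,b).
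\end{aligned}
$$
A motion is a **weak solution on $[0,T)$** if $\eta(0)=\eta_0$ and every test pair satisfies
$$\int_0^T\mathcal R(\eta,u;b,\varphi)\,dt+\int_{\Omega_{\eta_0}}u_0\cdot\varphi(0)+2\int_M\eta_1b(0)=0.\tag{6}$$

### 2.4 Main results

**Theorem 1.** *Assume (G). Let $\eta_0\in V$ be admissible with $S(\eta_0)=\emptyset$. Let $\eta_1\in L^2(\omega)$, $u_0\in L^2(\Omega_{\eta_0})^3$, $f\in L^2_{\rm loc}([0,\infty);L^2(X)^3)$ and $g\in L^2_{\rm loc}([0,\infty);L^2(M))$. Then there is a motion $(\eta,u)$ on $[0,\infty)$ which is a weak solution on $[0,T^*)$, where*
$$T^*=\inf\{t:Z(\eta(t))\text{ is not polar}\}\in(0,\infty].$$
*In particular, $T^*<\infty$ implies $Z(\eta(T^*))\ne\emptyset$. For a.e. $t>0$,*
$$\tfrac12\|u(t)\|_2^2+\|\partial_t\eta(t)\|_2^2+K(\eta(t))+2\int_0^t\|Du\|_2^2\le E_0+\int_0^t\Big(\int_X f\cdot u+\int_Mg\,\partial_t\eta\Big),\tag{7}$$
*where $E_0=\frac12\|u_0\|_2^2+\|\eta_1\|_2^2+K(\eta_0)$.*

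No condition is placed on the wet contact set. The usual compatibility conditions on $(u_0,\eta_1)$ may be imposed, but the proof does not use them.

**Corollary 2 (global existence).** *Suppose in addition that:*

1. *for some $\kappa'>0$, the map $\Lambda$ sends $(\omega\times(0,\infty))\cup(M\times(0,\kappa'))$ injectively into $X\setminus\Omega$, as is automatic for convex $\Omega$;*
2. *every compact subset of $\Lambda(\mathcal E\cap(\omega\times\mathbb R))$ is polar.*

*Then $T^*=\infty$ for all data.*

*Proof.* Condition 1 and (1) give $\chi_{\eta^+}\le1$ in (3), so $c=1$. Hence $Z(\eta)\subset\Lambda(\mathcal E\cap(\omega\times\mathbb R))$ for every admissible $\eta$. ∎

The corollary applies in the following cases.

* **The straight circular tube with open ends.** The focal set is the axis. The tube may dilate arbitrarily or collapse.
* **A periodic plate above a rigid bottom.** Here $\Omega=\{h_0(x_1,x_2)<x_3<1\}\subset\mathbb T^2\times\mathbb R$ with $h_0\in C^4$ and $h_0<1$, and $\omega$ is the top.
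* **A channel with open sides.** Here $\Omega=\Omega'\times(0,1)$ with $\Omega'\subset\mathbb R^2$ smooth and bounded, and one or both horizontal faces are clamped plates.
* **Convex vessels with elastic patches.** Here $\omega$ consists of finitely many pieces of planes, spheres and circular cylinders whose normal lines miss $\Gamma$.

As in [CGH], test functions vanish near contact, so no momentum balance or rebound law is prescribed on the contact set itself. We do not claim uniqueness, or that contact actually occurs. In general geometry, continuation past a non-polar set $Z$ is not proved here.

### 2.5 Theorem 1 contains the existence theorem of [ER]

If $\|\eta\|_\infty<\kappa$, then $\eta$ is admissible, $S(\eta)=\emptyset$, and $\Omega_\eta$ is the domain used in [ER]. Identity (6) is their weak formulation, and (7) gives their energy estimate by Gronwall's lemma.

Their test pairs are limits of sums of two kinds of pairs. The first kind is $(0,\varphi)$ with $\varphi$ vanishing near the shell. The second kind is $(b,\mathcal F_\eta b)$, where by continuity of their extension operator $\mathcal F_\eta$ we may take $b\in C_c^3$. Both kinds satisfy (5). Both are defined on a fixed Lipschitz domain, the first after extension by zero, and hence extend to $X$. So our solution is a solution in their sense until $\|\eta(t)\|_\infty$ reaches $\kappa$.

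## 3. Geometry

Below, "close" refers to the supremum norm.

**Lemma 3 (local structure).** *Let $\eta$ be admissible and $x\notin S(\eta)$. There is a neighbourhood $\mathcal U$ of $x$ such that the following holds for all $\tilde\eta\in V$ close to $\eta$.*

*(a) If $x\notin\Phi_\eta(M)$, then $\chi_{\tilde\eta}=\chi_\eta$ on $\mathcal U$. This function is constant if $x\notin\Gamma$, and equals $1_\Omega$ if $x\in\Gamma$.*

*(b) If $x=\Phi_\eta(q_0)$, there is a **box** $\mathcal B=Q\times(s_0-3\rho,s_0+3\rho)$, independent of $\tilde\eta$, on whose closure $\Lambda$ is an embedding. Here $s_0=\eta(q_0)$, and $Q$ is a coordinate square around $q_0$, with one side on $\partial M$ if $q_0\in\partial M$. We have $|\tilde\eta-s_0|<\rho$ on $Q$, and $\Phi_{\tilde\eta}(q)\in\Lambda(\mathcal B)$ only for $q\in Q$. On $\mathcal U\cup\Lambda(\mathcal B)$, the function $\chi_{\tilde\eta}$ is the indicator of*
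$$P_{\tilde\eta}=\Lambda\{(q,s)\in\mathcal B:s<\tilde\eta(q)\}.$$
*Moreover, for $q$ near $q_0$ and all $q'\in M$,*
$$|\Phi_{\tilde\eta}(q)-\Phi_{\tilde\eta}(q')|\ge c|q-q'|.\tag{8}$$

*Proof.* First take $\tilde\eta=\eta$. Part (a) follows from (2). If $x\in\Gamma$, then $\chi_\eta-1_\Omega$ is constant near $x$, and the constant is zero because $0\le\chi_\eta\le1$.

In (b), for $q_0\in M^\circ$ use (3) with $k=c=1$. For $q_0\in\partial M$, cut off $\eta$ outside a small neighbourhood of $q_0$ to obtain $\eta'$ with $\|\eta'\|_\infty<\kappa$. By (G), $\chi_{\eta'}$ has the stated form near $x$. By (2), $\chi_\eta-\chi_{\eta'}$ is constant near $x$, and again the constant is zero. Now choose $\rho$ small, and then $Q$ small.

By (1), $\chi_{\tilde\eta}-\chi_\eta$ comes from the region between the two graphs. By compactness, in case (a) no part of this region is mapped near $x$. In case (b), only the part near $(q_0,s_0)$ is. This gives the assertions for $\tilde\eta$. It also gives (8), since $\Lambda$ is bi-Lipschitz on the box. ∎

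After shrinking a box, we may assume that these assertions also hold for a slightly larger one. A box is **interior** if $q_0\in M^\circ$; we then take its image disjoint from $\Gamma$. For each box, fix $\lambda\in C_c^\infty(s_0-3\rho,s_0+3\rho)$ with $\lambda=1$ for $|s-s_0|\le2\rho$.

Traces on the shell are taken along the fibres $s\mapsto\Lambda(q,s)$. They are bounded from $W^{1,r}(P_\eta)$ to $L^r(Q)$. Translation in $s$, followed by mollification, gives the following density statement.

**(D)** A function in $W^{1,r}(P_\eta)$ that vanishes near the boundary of an interior box is the $W^{1,r}(P_\eta)$-limit of functions in $C^1_c(\Lambda(\mathcal B))$.

**Lemma 4 (local Korn inequality).** *Let $\eta$ be admissible, let $E\subset X\setminus S(\eta)$ be compact, and let $m<6$, $r<2$. For admissible $\tilde\eta$ close to $\eta$ and in a bounded subset of $V$, and for $U\in C^1(X)^3$,*
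$$\|U\|_{L^m(\Omega_{\tilde\eta}\cap E)}+\|\nabla U\|_{L^r(\Omega_{\tilde\eta}\cap E)}+\|U\circ\Phi_{\tilde\eta}\|_{L^3(\Phi_\eta^{-1}(E))}\le C\big(\|U\|_{L^2(\Omega_{\tilde\eta})}+\|DU\|_{L^2(\Omega_{\tilde\eta})}\big).$$
*If such functions $\eta_k$ converge uniformly to $\eta$ and the right side is bounded along $(\eta_k,U_k)$, then $1_{\Omega_{\eta_k}}U_k$ is precompact in $L^2(E)$, and $U_k\circ\Phi_{\eta_k}$ is precompact in $L^2(\Phi_\eta^{-1}(E))$.*

*Proof.* In case (a) of Lemma 3, the classical theorems on a fixed Lipschitz domain apply. So consider a box, and let $\Theta$ denote $\Lambda$ in its coordinates. The field $v_i=(U\circ\Theta)\cdot\partial_i\Theta$ satisfies $|Dv|\le C(|DU|+|U|)\circ\Theta$. We may therefore work on
$$G_h=\{(y,z):y\in Q,\ 0<z<h(y)\},\qquad h\ge2\rho,\quad\|h\|_{H^2}\le C.$$
Normalise so that $\|v\|_{L^2(G_h)}+\|Dv\|_{L^2(G_h)}\le1$.

For $L\in\mathbb N$, put $h_L(y)=\inf_{y'\in Q}(h(y')+L|y-y'|)$. This function is $L$-Lipschitz, increases with $L$, and satisfies $2\rho\le h_L\le h$. Since $h$ is bounded in $C^{0,\alpha}$ for every $\alpha<1$,
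$$h-h_L\le\sup_{d>0}(C_\alpha d^\alpha-Ld)\le C_\alpha' L^{-\alpha/(1-\alpha)}.$$
Thus $|G_h\setminus G_{h_L}|\le C_NL^{-N}$ for every $N$.

Let $B=\operatorname{diag}(1/L,1/L,1)$. The substitution $v\mapsto Bv(B\,\cdot)$ replaces $\nabla v$ by $B\nabla vB$ and $Dv$ by $B\,Dv\,B$. It turns $G_{h_L}$ into the subgraph of a $1$-Lipschitz function. Cut this subgraph into columns over squares of a fixed small side. Each column has bounded diameter and is star-shaped with respect to a ball of fixed radius. For such domains, the constant in Korn's inequality $\|\nabla v\|_2\le C(\|v\|_2+\|Dv\|_2)$ is uniform [OSY, Ch. I, §2]. Summing over the columns gives $\|\nabla v\|_{L^2(G_{h_L})}\le CL^2$.

Apply Hölder's inequality on the layers $G_{h_{2^{j+1}}}\setminus G_{h_{2^j}}$. For $N$ large,
$$\|\nabla v\|_{L^r(G_h)}\le C+C_N\sum_{j\ge0}2^{-jN(1/r-1/2)}4^{j}\le C.$$

Since $\nabla h$ is bounded in every $L^p$ with $p<\infty$, the flattened field $v(y,zh(y))$ is bounded in $W^{1,r}(Q\times(0,1))$ for every $r<2$. The Sobolev and trace theorems on this fixed domain give the remaining bounds and the compactness of the traces. Compactness in $L^2(E)$ follows from Rellich's theorem on compact subsets of $\Omega_\eta$, the $L^m$ bound, and $|\Omega_{\eta_k}\triangle\Omega_\eta|\to0$. ∎

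The next lemma is the only information about wet contact that the proof needs.

**Lemma 5 (thin gaps).** *Let $\eta$ be admissible and let $S'$ be a compact set of wet contact points. Then, for small $\varepsilon$,*
$$|\{x\in\Omega_\eta:\operatorname{dist}(x,S')<\varepsilon\}|\le C\varepsilon^2.$$

*Proof.* We may assume that $S'$ lies in a small ball, on the double of which $\chi_\eta=1-\sum1_{A_i}$. Let $\Sigma_i$ be the sheet bounding $A_i$. Let $Y$ be a maximal $\varepsilon$-separated subset of $S'$. The balls $B_x=B(x,2\varepsilon)$, $x\in Y$, cover the $\varepsilon$-neighbourhood of $S'$. Each $x\in Y$ lies on two sheets $\Sigma_i,\Sigma_j$ with $i\ne j$, so
$$|\Omega_\eta\cap B_x|\le e_i(x)+e_j(x),\qquad e_i(x):=\Big||A_i\cap B_x|-\tfrac12|B_x|\Big|.$$
It suffices to show $\sum_{x\in Y\cap\Sigma_i}e_i(x)\le C\varepsilon^2$ for each $i$.

Use normal coordinates $(y,s)$ for this sheet, so that $A_i=\{s>\eta(y)\}$. Cover the relevant $y$-region by $O(\varepsilon^{-2})$ grid squares $R$ of side $\varepsilon$. Let $R^*$ be the concentric square enlarged by a fixed large factor, and put $\mu_R=\|\nabla^2\eta\|_{L^2(R^*)}$. Then $\sum_R\mu_R^2\le C$. The scaled Sobolev–Poincaré inequalities give
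$$\inf_{l\text{ affine}}\|\eta-l\|_{L^\infty(R^*)}\le C\varepsilon\mu_R,\qquad \operatorname{osc}_R\eta\le C\big(\|\nabla\eta\|_{L^2(R)}+\varepsilon\mu_R\big).\tag{9}$$

Let $x\in\Sigma_i$ lie above $R$. In the coordinates, $B_x$ differs from an ellipsoid centred at $x$ by a set of measure $O(\varepsilon^4)$, and the Jacobian varies by $O(\varepsilon)$ on it. Shift the affine function $l$ from (9) so that its graph passes through $x$. This graph bisects the ellipsoid, whatever its slope. The region between the graphs of $l$ and $\eta$ over $R^*$ has measure at most $C\varepsilon^3\mu_R$. Therefore
$$e_i(x)\le C\varepsilon^3(\varepsilon+\mu_R).$$

The number $k_R$ of points of $Y\cap\Sigma_i$ above $R$ is at most $C(1+\varepsilon^{-1}\operatorname{osc}_R\eta)$. By (9), $\sum_R k_R^2\le C\varepsilon^{-2}$. Hence
$$\sum_{x\in Y\cap\Sigma_i}e_i(x)\le C\varepsilon^3\Big(\sum_Rk_R^2\Big)^{1/2}\Big(\sum_R(\varepsilon+\mu_R)^2\Big)^{1/2}\le C\varepsilon^2.\qquad∎$$

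Consequently, the cutoffs $\theta_\varepsilon=\min\{1,(\varepsilon^{-1}\operatorname{dist}(\cdot,S')-1)^+\}$ satisfy, for every $w\in L^2(\Omega_\eta)$,
$$\int_{\Omega_\eta}|w||\nabla\theta_\varepsilon|\le C\|w\|_{L^2(\Omega_\eta\cap\{\operatorname{dist}(\cdot,S')<2\varepsilon\})}\longrightarrow0.\tag{10}$$

**Proposition 6.** *For a motion and a.e. $t$, we have $u\circ\Phi_\eta=\partial_t\eta\,\nu$ a.e. on the free set. At $\mathcal H^2$-a.e. wet contact point, exactly two sheets meet, and their velocities $\partial_t\eta\,\nu$ agree.*

*Proof.* In an interior box, (2) and (D) give (4) with $u\circ\Phi_\eta$ in place of $\partial_t\eta\,\nu$. So the symmetric tensor product of their difference with $N_\eta\ne0$ vanishes. Hence the difference vanishes.

Near a wet point, insert $(1-\theta_\varepsilon)\Psi$ in (4), where $S'=S(\eta)\cap\operatorname{supp}\Psi$. The left side tends to zero by (10). By the area formula for the $W^{1,4}$ map $\Phi_\eta$, the symmetric part of $\sum_iv_i\otimes n_i$ vanishes $\mathcal H^2$-a.e. on the wet set. Here $v_i$ and $n_i$ are the velocities and unit normals of the sheets. At $\mathcal H^2$-a.e. such point all sheets are differentiable. Since the $A_i$ are disjoint, there are two sheets and $n_1=-n_2$. Thus $v_1=v_2$. ∎

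## 4. A uniqueness lemma

Fix an admissible $\eta$. A **stationary pair** $(\beta,\varphi)$ consists of $\beta\in C^3_c(\omega)$ supported on free points, and $\varphi\in W^{1,4}(X)^3$ compactly supported in $X\setminus S(\eta)$, such that $\operatorname{div}\varphi=0$ in $\Omega_\eta$ and (5) holds.

**Lemma 7.** *Suppose $Z(\eta)$ is polar. Let $w\in L^2(\Omega_\eta)^3$ and $\xi\in L^2(\omega)$ satisfy*
$$\int_{\Omega_\eta}w\cdot\nabla\psi=\int_M\xi J_\eta\,(\psi\circ\Phi_\eta)\qquad\text{for all }\psi\in C^1_c(X\setminus\Gamma),\tag{11}$$
$$\int_{\Omega_\eta}w\cdot\varphi+2\int_M\xi\,\frac{\beta}{J_\eta}=0\qquad\text{for all stationary pairs}.\tag{12}$$
*Then $w=0$, and $\xi=0$ a.e. on the free set.*

*Proof.* **Step 1: a potential and its boundary values.** Test (12) with solenoidal fields in $C_c^\infty(\Omega_\eta)$. By de Rham's theorem, $w=\nabla p$ with $p\in H^1_{\rm loc}(\Omega_\eta)$. Integration along fibres shows that $p\in H^1(P_\eta)$ for every interior box. Also, $p$ is $H^1$ up to the boundary near each point of $\Gamma\setminus\Phi_\eta(M)$, where the domain is Lipschitz.

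Fix a component $O$ of $\Omega_\eta$. Consider finite sums $(\beta,F)$ of pairs of the following two types.

* (i) $\beta\in C^3_c(Q\cap\omega)$ and $F\circ\Lambda=\lambda(s)\beta\nu/J$ in an interior box with $P_\eta\subset O$, with $F=0$ elsewhere.
* (ii) $\beta=0$, and $F$ is smooth and supported in a small neighbourhood of a point of $(\Gamma\cap\partial O)\setminus\Phi_\eta(M)$.

In type (i), $\operatorname{div}F=\lambda'\beta/J$ vanishes near the shell. For any such sum,
$$\int_O\operatorname{div}F=\int_M\beta+\int_\Gamma F\cdot\nu_\Gamma.\tag{13}$$

Suppose this flux is zero. On $O$, the function $\operatorname{div}F$ vanishes outside finitely many Lipschitz subdomains whose closures miss $\Phi_\eta(M)$. Join these subdomains by finite chains of balls compactly contained in $O$. Then $\operatorname{div}F|_O$ is a finite sum of mean-zero $L^4$ functions, each supported in one subdomain or ball.

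Bogovskiĭ's theorem [Ga, Ch. III] solves the divergence equation in $W^{1,4}_0$ of each of these sets. We obtain $v\in W^{1,4}(X)^3$ that vanishes outside $O$ and near $\Phi_\eta(M)$, with $\operatorname{div}v=\operatorname{div}F$ in $O$. No uniform bound on $v$ is needed.

Now $(\beta,F-v)$ is a stationary pair. Integrating by parts in (12) gives
$$\int_M\Big(p\circ\Phi_\eta+\frac{2\xi}{J_\eta}\Big)\beta+\int_\Gamma p\,F\cdot\nu_\Gamma=0.$$
This linear functional of $(\beta,F)$ vanishes on the kernel of (13), so it is a constant multiple of (13). Subtract that constant from $p$ on $O$. Doing this on every component, we obtain
$$p\circ\Phi_\eta=-\frac{2\xi}{J_\eta}\ \text{ on the free part of }\omega,\qquad p=0\ \text{ on }\Gamma\setminus\Phi_\eta(M).\tag{14}$$

**Step 2: a truncated energy identity.** Let $\zeta:X\to[0,1]$ be Lipschitz and vanish near $S(\eta)\cup\partial M$. Then (11) holds for $\psi=\zeta\arctan p$. To see this, localise by a finite partition of unity. In interior boxes use (D). Near $\Gamma$ use the zero trace in (14). In the interior of $\Omega_\eta$ mollify.

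Since $\xi=0$ outside $\omega$, (14) gives
$$\int_{\Omega_\eta}\zeta\frac{|w|^2}{1+p^2}+\int_M(\zeta\circ\Phi_\eta)\,J_\eta\,\xi\arctan\frac{2\xi}{J_\eta}=-\int_{\Omega_\eta}(\arctan p)\,w\cdot\nabla\zeta.\tag{15}$$
Both integrands on the left are nonnegative.

**Step 3: removing the cutoff.** Let $\zeta_j$ be cutoffs for the polar set $Z(\eta)\cup\partial M$. The set $S'=S(\eta)\cap\operatorname{supp}\zeta_j$ is a compact set of wet points. Take $\zeta=\zeta_j\theta_\varepsilon$ in (15) and let $\varepsilon\to0$. By (10) and Fatou's lemma, the left side of (15) with $\zeta=\zeta_j$, with the second integral restricted to the free set, is at most $\frac\pi2\|w\|_2\|\nabla\zeta_j\|_2$. Letting $j\to\infty$ proves the lemma. ∎

## 5. Approximate solutions

### 5.1 A barrier

Let $\mathcal O$ be the set of admissible $\eta$ with $S(\eta)=\emptyset$. It is open in $V$, by Lemma 3 and the upper semicontinuity of $S$.

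For large $n$, choose a $C^3$ function $W_n\ge0$ on $(M\times\mathbb R)\setminus\mathcal E$ such that $W_n\ge\operatorname{dist}(\cdot,\mathcal E)^{-4}$ near $\mathcal E$, and $W_n=0$ where $\operatorname{dist}(\cdot,\mathcal E)\ge1/n$. Choose a smooth $\phi\ge0$ on $(0,\infty)$ with $\phi(d)=d^{-8}$ near $0$ and $\phi=0$ on $[1,\infty)$. Put
$$B_n(\eta)=\int_MW_n(q,\eta(q))\,dA+\iint_{M\times M}\phi\Big(n\frac{|\Phi_\eta(q)-\Phi_\eta(q')|}{|q-q'|}\Big)\,dA\,dA'.$$
This functional has three properties.

**(B1)** On $\mathcal O$, $B_n$ has a locally Lipschitz derivative. Indeed, by (8) the argument of $\phi$ is locally bounded below. Since $V\subset C^{0,1/2}$, the first two variations of the second integrand are bounded by the integrable function $C|q-q'|^{-1}$.

**(B2)** If $\eta_k\in\mathcal O$ converge to $\eta$ in $V$ and $B_n(\eta_k)$ is bounded, then $\eta\in\mathcal O$. Indeed, $\eta$ is admissible, and $B_n(\eta)<\infty$ by Fatou's lemma. If $(q_0,\eta(q_0))\in\mathcal E$, the first integrand would exceed $c|q-q_0|^{-2}$ near $q_0$. If $\Phi_\eta(q_0)=\Phi_\eta(q_0')$ with $q_0\neq q_0'$, the second would exceed $c(|q-q_0|+|q'-q_0'|)^{-4}$ near $(q_0,q_0')$. Neither function is integrable.

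**(B3)** Let $\eta$ be admissible and $M'$ a compact set of free points. By (8), for large $n$ we have $B_n'(\tilde\eta)b=0$ for all $\tilde\eta\in\mathcal O$ close to $\eta$ and all $b\in V$ supported in $M'$. Likewise, $B_n(\eta_0)=0$ for large $n$.

### 5.2 An ordinary differential equation

Set $\ell=n^{-12}$, $\delta=\ell^8$ and $f_n=f1_{\{|f|\le n\}}$. A hat denotes spatial mollification at scale $\ell$, and a dot denotes $\partial_t$.

We seek $U(t)\in H^3(X)^3$ and $\eta(t)\in\mathcal O$ such that, for all $(b,\varphi)\in V\times H^3(X)^3$,
$$
\begin{aligned}
&\int_{\Omega_\eta}\Big(\dot U\cdot\varphi+2DU:D\varphi+\tfrac12(U\cdot\nabla)U\cdot\varphi-\tfrac12(U\cdot\nabla)\varphi\cdot U-f_n\cdot\varphi\Big)\\
&\quad+\int_M\Big(2\ddot\eta\,b+\tfrac12J_\eta\dot\eta\,(U\cdot\varphi)\circ\Phi_\eta-gb\Big)+2K(\eta,b)+\Pi_n(b,\varphi)=0,
\end{aligned}\tag{16}
$$
where
$$
\begin{aligned}
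\Pi_n(b,\varphi)={}&\delta(\dot U,\varphi)_{H^3}+\delta(\ddot\eta,b)_V+n^{-1}(\dot\eta,b)_V+B_n'(\eta)b\\
&+n\int_{\Omega_\eta}\operatorname{div}U\operatorname{div}\varphi+n\int_M(U\circ\Phi_\eta-\dot\eta\nu)\cdot(\varphi\circ\Phi_\eta-b\nu).
\end{aligned}
$$
The initial values are $U(0)=\hat u_0$, $\eta(0)=\eta_0$ and $\dot\eta(0)=\eta_{1,n}\in V$. We choose $\eta_{1,n}\to\eta_1$ in $L^2$ with $\delta\|\eta_{1,n}\|_V^2\to0$. Note that $\delta\|\hat u_0\|^2_{H^3}\le C\delta\ell^{-6}\to0$.

The bilinear form acting on $(\dot U,\ddot\eta)$ is coercive on $H^3\times V$. We have $H^3\subset C^1_b$, and (1) gives $\|\chi_\eta-\chi_{\tilde\eta}\|_1\le C\|\eta-\tilde\eta\|_\infty$ on bounded sets. Together with (B1), this shows that (16) is a Carathéodory differential equation for $(U,\eta,\dot\eta)\in H^3\times\mathcal O\times V$, locally Lipschitz in the state. It has a unique maximal solution $(U_n,\eta_n)$. We write $\Omega_n,\Phi_n,J_n$ for the corresponding objects.

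Differentiating (1) gives
$$\frac d{dt}\int_{\Omega_n}\psi=\int_{\Omega_n}\partial_t\psi+\int_MJ_n\dot\eta_n\,(\psi\circ\Phi_n).\tag{17}$$
Testing (16) with $(\dot\eta_n,U_n)$ therefore yields
$$\dot E_n+d_n=\int_{\Omega_n}f_n\cdot U_n+\int_Mg\dot\eta_n,\tag{18}$$
where
$$
\begin{aligned}
E_n&=\tfrac12\|U_n\|^2_{L^2(\Omega_n)}+\|\dot\eta_n\|_2^2+K(\eta_n)+B_n(\eta_n)+\tfrac\delta2\big(\|U_n\|_{H^3}^2+\|\dot\eta_n\|_V^2\big),\\
d_n&=2\|DU_n\|^2_{L^2(\Omega_n)}+n\|\operatorname{div}U_n\|^2_{L^2(\Omega_n)}+n\|U_n\circ\Phi_n-\dot\eta_n\nu\|_2^2+n^{-1}\|\dot\eta_n\|_V^2.
\end{aligned}
$$
Since $E_n(0)\to E_0$, Gronwall's lemma gives, uniformly in $n$,
$$\sup_{t\le T}\big(E_n+\|\eta_n\|_V^2\big)+\int_0^Td_n\le C_T.\tag{19}$$

The solution is global. Suppose the maximal time were finite. Since $\dot\eta_n$ is bounded in $V$, the function $\eta_n(t)$ converges in $V$ at that time, and the limit lies in $\mathcal O$ by (B2). Hence $B_n'(\eta_n)$ stays bounded, and (16) shows that $(\dot U_n,\ddot\eta_n)$ is integrable in $H^3\times V$. The whole state then converges and the solution continues, a contradiction.

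### 5.3 The limit motion

Put $u_n=1_{\Omega_n}U_n$. By (19) and the Arzelà–Ascoli theorem, a subsequence satisfies, on every bounded time interval,
$$\eta_n\to\eta\ \text{ in }C_tW^{1,4},\qquad \eta_n\overset*\rightharpoonup\eta\ \text{ in }L^\infty_tV,\qquad(u_n,\dot\eta_n)\overset*\rightharpoonup(u,\partial_t\eta)\ \text{ in }L^\infty_tL^2.$$
Each $\eta(t)$ is admissible, and $\chi_{\eta_n}\to\chi_\eta$ in $C_tL^1$. So $u$ vanishes outside the limit fluid region.

By Lemma 3, each compact subset of that region lies in the $n$-th fluid region for large $n$. Hence $1_{\Omega_n}DU_n\rightharpoonup Du$ in $L^2_tL^2_x$, and $\operatorname{div}u=0$. By Lemma 4 and a covering argument, locally off $\mathcal S$,
$$u_n\text{ is bounded in }L^2_tL^m_x\quad(m<6),\qquad1_{\Omega_n}\nabla U_n\rightharpoonup\nabla u\ \text{ in }L^2_tL^r_x\quad(1<r<2).\tag{20}$$

Apply (2) to $F=\Psi U_n$. We have $N_{\eta_n}\to N_\eta$ in $C_tL^2$ and $U_n\circ\Phi_n-\dot\eta_n\nu\to0$ in $L^2_tL^2$, so (4) follows. Thus $(\eta,u)$ is a motion. Inequality (7) follows from (18) by weak lower semicontinuity.

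Define $T^*$ as in Theorem 1. The upper semicontinuity of $S$ and $Z$ gives $T^*>0$, and $Z(\eta(T^*))\ne\emptyset$ if $T^*<\infty$. It remains to prove (6).

### 5.4 The penalty terms disappear

**Lemma 8.** *Let $I$ be a compact time interval, and let $\mathcal K\subset(I\times X)\setminus\mathcal S$ be compact. Suppose that for large $n$:*

1. *$\operatorname{supp}\varphi_n\subset\mathcal K$, and $(t,\Phi_{\eta(t)}(q))\in\mathcal K$ on $\operatorname{supp}b_n$;*
2. *$\varphi_n$ is bounded in $H^1(I;L^2)\cap L^3(I;W^{1,3})$;*
3. *$b_n\in H^1(I;V)$, with $\|b_n\|_V\le C$ and $\|\dot b_n\|_V\le C(1+\|\dot\eta_n\|_V)$;*
4. *$\operatorname{div}\varphi_n=0$ in $\Omega_n$, and $\varphi_n\circ\Phi_n=b_n\nu$.*

*Then, uniformly for $t_1,t_2\in I$,*
$$\Big[\int_Xu_n\cdot\hat\varphi_n+2\int_M\dot\eta_nb_n\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\mathcal R(\eta_n,U_n;b_n,\hat\varphi_n)\,dt+o(1).\tag{21}$$

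*Proof.* Test (16) with $(b_n,\hat\varphi_n)$ and use (17). All supports lie in a slightly larger compact set off $\mathcal S$. On this set, Lemmas 3 and 4 apply with uniform constants. We estimate the errors using (19).

*Regularising terms.* After integration by parts in time, the first two terms of $\Pi_n$ contribute $O(\sqrt\delta\,\ell^{-3})$ and $O(\sqrt\delta+\delta n)$. The third contributes $O(n^{-1/2})$. The barrier term vanishes by (B3).

*Divergence penalty.* In $\Omega_n$, the function $\operatorname{div}\hat\varphi_n$ vanishes at distance greater than $\ell$ from $\Gamma\cup\Phi_n(M)$. The $\eta_n$ are uniformly $\frac12$-Hölder, so the relevant part of this layer has measure $O(\ell^{1/2})$. Hölder's inequality gives
$$\|\operatorname{div}\hat\varphi_n\|_{L^2(\Omega_n)}\le C\ell^{1/12}\|\varphi_n\|_{W^{1,3}}.$$
The contribution is $O(\sqrt n\,\ell^{1/12})=O(n^{-1/2})$.

*Boundary terms.* In a box, integrate $\partial_s|\psi|^6$ along the fibres and use $\|\psi\|_{15/2}\le C\|\psi\|_3^{2/5}\|\psi\|_{W^{1,3}}^{3/5}$. This gives
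$$\|\psi\circ\Phi_n\|_{L^6(Q)}\le C\|\psi\|_{L^3(X)}^{1/3}\|\psi\|_{W^{1,3}(X)}^{2/3}.$$
With $\psi=\hat\varphi_n-\varphi_n$, we obtain
$$\|\hat\varphi_n\circ\Phi_n-b_n\nu\|_{L^6(M)}\le C\ell^{1/3}\|\varphi_n\|_{W^{1,3}}.$$
So the slip penalty contributes $O(\sqrt n\,\ell^{1/3})$. Replacing $\hat\varphi_n\circ\Phi_n$ by $b_n\nu$ in $\int_M J_n\dot\eta_n(U_n\cdot\hat\varphi_n)\circ\Phi_n$ costs $O(\ell^{1/3})$. Here we use that $\dot\eta_n$ is bounded in $L^\infty_tL^2$, and that $U_n\circ\Phi_n$ is locally bounded in $L^2_tL^3$.

Finally, $f_n\to f$ in $L^2_tL^2_x$. ∎

To verify condition 4, we use the following observation. Suppose $\varphi$ satisfies (5) for a configuration $\eta$ and is solenoidal in $\Omega_\eta$. Then, for every $\tilde\eta\in\mathcal O$ close to $\eta$,
$$\operatorname{div}\varphi=0\ \text{ in }\Omega_{\tilde\eta},\qquad\varphi\circ\Phi_{\tilde\eta}=\frac{\beta}{J_{\tilde\eta}}\nu.\tag{22}$$
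Indeed, up to a null set, $\Omega_{\tilde\eta}\setminus\Omega_\eta$ lies in the image of the band. There $\operatorname{div}\varphi=J^{-1}\partial_s\beta=0$, outside the null set $\Lambda\{J=0\}$. The trace formula is immediate from (5).

## 6. Compactness

**Proposition 9.** *Let $T<T^*$ and $\theta\in C_c(([0,T]\times X)\setminus\mathcal S)$. Then*
$$y_n(t)=\big(\theta(t,\cdot)u_n(t),\ \theta(t,\Phi_{\eta(t)})\dot\eta_n(t)\big)$$
*converges strongly in $L^2(0,T;H)$, where $H=L^2(X)^3\times L^2(M)$.*

*Proof.* For $L>0$, let $I_n^L=\{t\in[0,T]:d_n(t)\le L\}$. By (19), its complement has measure at most $C/L$.

*Claim.* Suppose that, along a subsequence, $t_n,t_n'\in I_n^L$ and $t_n-t_n'\to0$. Then, along a further subsequence, $y_n(t_n)$ and $y_n(t_n')$ converge strongly in $H$ to the same limit.

To prove the claim, we may assume that $t_n,t_n'\to t_0$, and that $(u_n,\dot\eta_n)(t_n)$ and $(u_n,\dot\eta_n)(t_n')$ converge weakly in $H$. At these times,
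$$\|DU_n\|_{L^2(\Omega_n)}^2\le L,\qquad\|\operatorname{div}U_n\|^2_{L^2(\Omega_n)}+\|U_n\circ\Phi_n-\dot\eta_n\nu\|_2^2\le L/n.$$
By Lemma 4, both sequences converge strongly away from the contact set of $\eta(t_0)$. Let $(w,\xi)$ be the difference of the two weak limits. Formula (2) with $F=\psi U_n$ shows that each limit satisfies (11) for $\eta(t_0)$. Hence so does $(w,\xi)$.

Let $(\beta,\varphi)$ be a stationary pair for $\eta(t_0)$. By (22), Lemma 8 applies on a small interval around $t_0$, with $\varphi_n=\varphi$ and $b_n=\beta/J_n$. Condition 3 holds because $H^2(M)$ is an algebra and $J_n\ge c$ on $\operatorname{supp}\beta$. Also, $\dot b_n$ is bounded in $L^\infty_tL^2$.

On the fluid region near $\operatorname{supp}\varphi$, Lemma 4 and (19) give
$$\|U_n\|_3\le\|U_n\|_2^{1/3}\|U_n\|_4^{2/3}\le C(1+d_n)^{1/3},\qquad\|\nabla U_n\|_{3/2}\le C(1+d_n)^{1/2}.$$
Since $\hat\varphi$ is bounded in $W^{1,4}\subset L^\infty$, it follows that
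$$|\mathcal R(\eta_n,U_n;b_n,\hat\varphi)|\le C\big((1+d_n)^{5/6}+\|f\|_2+\|g\|_2\big).$$
The right side is bounded in $L^{6/5}$ in time. Its integral between $t_n$ and $t_n'$ therefore tends to zero, and (21) gives (12) for $(w,\xi)$.

The set $Z(\eta(t_0))$ is polar because $t_0<T^*$. Lemma 7 now proves the claim.

By contradiction, the claim implies that
$$\epsilon_L(\tau):=\limsup_n\ \sup\{\|y_n(t)-y_n(t')\|_H:t,t'\in I_n^L,\ |t-t'|\le\tau\}$$
tends to zero as $\tau\to0$. Divide $[0,T]$ into finitely many intervals of length at most $\tau$. On each interval, let $\bar y_n$ be the value of $y_n$ at some point of $I_n^L$ in that interval, or zero if there is none.

For fixed $L$ and $\tau$, the claim with $t_n=t_n'$ shows that $(\bar y_n)$ is precompact in $L^2(0,T;H)$. Since $y_n$ is bounded in $L^\infty(0,T;H)$,
$$\limsup_n\|y_n-\bar y_n\|^2_{L^2(0,T;H)}\le T\epsilon_L(\tau)^2+C/L.$$
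Choosing $L$ large and then $\tau$ small shows that $(y_n)$ is precompact. Since it converges weakly, it converges strongly. ∎

## 7. Proof of the momentum identity

Let $(b,\varphi)$ be a test pair on $[0,T^*)$. Choose $T<T^*$ such that the pair is supported in $[0,T)$. By (22), $\varphi$ has trace $(bJ_\eta/J_n)\nu$ on the $n$-th shell. The function $bJ_\eta/J_n$ need not converge strongly in $V$, so we correct the pair locally.

By a partition of unity in $(t,q)$, write $b=\sum_ib^i$. We arrange that $b^i$ is supported in $I_i\times Q_i$, where $Q_i\Subset\omega$ is the base of an interior box that is valid for $\eta(t)$ and $\eta_n(t)$ whenever $t\in I_i$ and $n$ is large. Choose $\vartheta^i\in C_c^3(Q_i)$ with $\int_M\vartheta^i=1$, and put
$$c_n^i(t)=\int_Mb^i(J_n-J_\eta),\qquad\gamma_n^i=b^i(J_n-J_\eta)-c_n^i\vartheta^i.$$
The functions $c^i_n$ are bounded in $W^{1,\infty}(0,T)$. By Proposition 9 and the convergence of $\eta_n$,
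$$c_n^i\to0\ \text{ in }H^1(0,T),\qquad\gamma_n^i\to0\ \text{ in }H^1_tL^2\cap L^\infty_tW^{1,4}.$$

Write $dA=a\,dy$ on $Q_i$. The function $a\gamma_n^i$ has mean zero on this square. Bogovskiĭ's operator on $Q_i$ gives a planar field $Y_n^i$ with zero boundary values and $\operatorname{div}_yY_n^i=a\gamma_n^i$. The field
$$\big(-\lambda'(s)Y_n^i,\ \lambda(s)a\gamma_n^i\big)$$
is solenoidal in the coordinates $(y,s)$ and vanishes on the boundary of the box. Let $\varphi_n^i$ be its Piola transform under $\Lambda$, extended by zero. Then $\varphi^i_n$ is solenoidal in $X$ and has trace $\gamma_n^i\nu/J_n$ on the $n$-th shell. It tends to zero in $H^1_tL^2\cap L^\infty_tW^{1,4}$.

Set
$$\varphi_n=\varphi+\sum_i\varphi_n^i,\qquad b_n=\frac{bJ_\eta+\sum_i\gamma_n^i}{J_n}=b-\sum_i\frac{c_n^i\vartheta^i}{J_n}.$$
These pairs satisfy the hypotheses of Lemma 8 on $[0,T]$, and they vanish at $t=T$. Moreover,
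$$b_n\to b\ \text{ in }L^\infty_tV\cap H^1_tL^2,\qquad\hat\varphi_n\to\varphi\ \text{ in }H^1_tL^2\cap L^3_tW^{1,3}.$$
The fields $\hat\varphi_n$ are also bounded in $L^\infty_tL^4$ and converge in $L^4$ for a.e. $t$.

We pass to the limit in (21) with $t_1=0$ and $t_2=T$. By Proposition 9, (19), (20) and interpolation,
$$u_n\to u\quad\text{in }L^2_tL^5_x\cap L^3_tL^3_x$$
near the supports of the test fields. This handles the term $(U_n\cdot\nabla)\hat\varphi_n\cdot U_n$.

By dominated convergence, $u_n\otimes\hat\varphi_n\to u\otimes\varphi$ in $L^2_tL^{20/9}_x$. Together with (20) for $r=20/11$, this handles the term $(U_n\cdot\nabla)U_n\cdot\hat\varphi_n$.

In the quadratic boundary term, both $\dot\eta_n$ and $\nu\cdot(U_n\circ\Phi_n)$ converge strongly to $\partial_t\eta$ in $L^2$ near the supports of the $b_n$, while $J_nb_n$ converges uniformly. Every other term, including the initial terms, pairs a weakly convergent sequence with a strongly convergent one.

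We obtain (6). This completes the proof of Theorem 1. ∎

## References

[BKLM1] M. Bukal, I. Kukavica, L. Li, B. Muha, *A no-contact result for a plate-fluid interaction system in dimension three*, arXiv:2510.09992.

[BKLM2] M. Bukal, I. Kukavica, L. Li, B. Muha, *A global existence result on weak solutions for the 3D Navier–Stokes-plate system with no contact*, arXiv:2511.22754.

[CDEG] A. Chambolle, B. Desjardins, M. J. Esteban, C. Grandmont, *Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate*, J. Math. Fluid Mech. 7 (2005).

[CGH] J.-J. Casanova, C. Grandmont, M. Hillairet, *On an existence theory for a fluid-beam problem encompassing possible contacts*, J. Éc. polytech. Math. 8 (2021), 933–971.

[ER] H. Eberlein, M. Růžička, *Global weak solutions for an Newtonian fluid interacting with a Koiter type shell under natural boundary conditions*, arXiv:1807.07348.

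[G] C. Grandmont, *Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate*, SIAM J. Math. Anal. 40 (2008).

[Ga] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[GH] C. Grandmont, M. Hillairet, *Existence of global strong solutions to a beam-fluid interaction system*, Arch. Ration. Mech. Anal. 220 (2016), 1283–1333.

[KMT] M. Kampschulte, B. Muha, S. Trifunović, *Global weak solutions to a 3D/3D fluid-structure interaction problem including possible contacts*, arXiv:2304.11809.

[L] D. Lengeler, *Global weak solutions for an incompressible, generalized Newtonian fluid interacting with a linearly elastic Koiter shell*, arXiv:1212.3435.

[Liu] Y. Liu, *Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam*, arXiv:2610.22090.

[LR] D. Lengeler, M. Růžička, *Weak solutions for an incompressible Newtonian fluid interacting with a Koiter type shell*, Arch. Ration. Mech. Anal. 211 (2014).

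[MR] C. Mîndrilă, A. Roy, *Existence of weak solutions for incompressible fluid-Koiter shell interactions with Navier slip boundary condition*, arXiv:2602.20016.

[MS] B. Muha, S. Schwarzacher, *Existence and regularity of weak solutions for a fluid interacting with a non-linear shell in three dimensions*, arXiv:1906.01962.

[OSY] O. A. Oleinik, A. S. Shamaev, G. A. Yosifian, *Mathematical Problems in Elasticity and Homogenization*, North-Holland, 1992.

[T] S. Trifunović, *Contact in fluid-plate interaction: formation and detachment*, arXiv:2505.10508.
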